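# Sharp Sobolev inequalities for the Dirac operator in high dimensions, and the norm of the Cauchy transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank and Loss asked for the sharp constant in the conformally invariant Sobolev inequality for the Dirac operator on $\mathbb R^d$. The answer was known only for $d\le4$. We determine the constant and all optimizers in every sufficiently large dimension. In the plane we solve the problem for every exponent. This gives the exact norm of the Cauchy transform from $L^p$ to $L^{2p/(2-p)}$ for all $1<p<2$.

## 1. Introduction

Let $\gamma_1,\dots,\gamma_d$ be Hermitian $N\times N$ matrices, of any size $N$, with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. Put $D=\gamma\cdot(-i\nabla)$. For $y\in\mathbb R^d$ and $a\in\mathbb C^N$ write $y\cdot a=-i\sum_j y_j\gamma_ja$. We denote by $\langle\cdot,\cdot\rangle$ the *real part* of the Hermitian product. For $1<p<d$ and $q=dp/(d-p)$ let
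$$
S_{d,p}=\inf\Big\{\frac{\|D\psi\|_p}{\|\psi\|_q}:\ 0\neq\psi\in L^q(\mathbb R^d,\mathbb C^N),\ D\psi\in L^p\Big\}.
$$
Let $K_{d,p}$ be the sharp constant in the scalar inequality $\|\nabla f\|_p\ge K_{d,p}\|f\|_q$. Its optimizers are the multiples, translates and dilates of $(1+|y|^{p'})^{-d/q}$ [1, 3, 12]. For real $f$ we have $|D(fa)|=|\nabla f||a|$, so $S_{d,p}\le K_{d,p}$. There is no diamagnetic inequality for $D$, so the scalar proofs do not give the converse.

### Previous results

The identity $\|D\psi\|_2=\|\nabla\psi\|_2$ settles $p=2$, and duality then settles $p=2d/(d+2)$.

In their work on zero modes, Frank and Loss [5] posed the problem of finding $S_{d,p}$ at the conformally invariant exponent $p=2d/(d+1)$. They conjectured that Killing spinors, whose quotient is $\frac d2|\mathbb S^d|^{1/d}$, are optimal. Wang and Zhang [13] disproved this. Bieganowski and Mederski [2] showed that $K_{d,p}<\frac d2|\mathbb S^d|^{1/d}$ for all $d$.

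The best result to date is due to Seo [11]. For $p=2d/(d+1)$ and $d=2,3,4$, he proved that $S_{d,p}=K_{d,p}$ and classified the optimizers. To my knowledge, no other case was known.

### New results

**Theorem A.** *There is an absolute constant $d_0$ such that the following holds for all $d\ge d_0$. If $p=\frac{2d}{d+1}$ and $q=\frac{2d}{d-1}$, then*
$$
S_{d,p}=K_{d,p}=d\left(\frac{|\mathbb S^{d-1}|\,\Gamma(\frac{d-1}2)\Gamma(\frac{d+1}2)}{q\,\Gamma(d)}\right)^{1/d}.
$$
*The optimizers are exactly the conformal images of $(1+|y|^q)^{-(d-1)/2}a$, where $a\in\mathbb C^N\setminus\{0\}$.*

The conformal group acts by translations, dilations, rotations and the Kelvin transform $\psi\mapsto|y|^{-d}\,y\cdot\psi(y/|y|^2)$. It preserves both norms [5, 11].

The second theorem goes beyond the conformal exponent. Let
$$
\mathcal Cg(z)=\frac1\pi\int_{\mathbb C}\frac{g(w)}{z-w}\,dA(w)
$$
be the Cauchy transform, which inverts $\bar\partial$.

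**Theorem B.** *Let $1<p<2$ and $q=\frac{2p}{2-p}$. Put $r_-=\min(p',q)$ and $r_+=\max(p',q)$. Then*
$$
\|\mathcal C\|_{L^p\to L^q}=\frac2{S_{2,p}}=\frac1{2\pi}\Big(\frac{r_+}{r_-}\Big)^{1/r_-}\sqrt{p'q\,\sin\frac{2\pi}q}.
$$
*For $p\ne\frac43$, the extremals are exactly the functions $g=\bar\partial\psi$ with*
$$
\psi=\frac{c}{(1+\lambda|z-z_0|^{p'})^{2/q}}\quad(p>\tfrac43),\qquad
\psi=\frac{c\,\overline{(z-z_0)}}{(1+\lambda|z-z_0|^{q})^{2/q}}\quad(p<\tfrac43),
$$
*where $c\ne0$, $\lambda>0$ and $z_0\in\mathbb C$. In particular, $S_{2,p}=K_{2,p}$ if and only if $p\ge\frac43$.*

For $p=\frac43$ this is Seo's value $2/\pi$.

**Corollary.** *The inequality $\|\nabla f\|_q\le S_{d,p}^{-1}\|\Delta f\|_p$, for real $f$ with $\nabla f\in L^q$, is sharp and attained in the case of Theorem A, and also for $d=2$ and $1<p\le\frac43$.*

Indeed, apply the theorems to $\nabla f\cdot a$ and to $2\partial f$. The optimizers $(1+|y|^q)^{-d/q}\,y\cdot a$ and $(1+|z|^q)^{-2/q}\bar z$ have this form, with $f$ radial.

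**What remains open.** Theorem A solves the spinorial problem of Frank and Loss in all but finitely many dimensions. I have not computed $d_0$, and the range $5\le d<d_0$ is not settled. There, Proposition 4 gives $S_{d,p}$ up to an explicit factor $1+O(d^{-2})$. Nonconformal exponents in dimensions $d\ge3$ are not treated.

### Method

For Theorem A, a pointwise Schrödinger–Lichnerowicz computation turns each optimizer into an almost optimal subsolution of the Yamabe equation. This step follows the approach of [8, 5, 11], with a different conformal factor. The stability theorem of [4] then shows that the optimizer is close to a twistor spinor. The main step upgrades this closeness to *exact* symmetry, by a spectral gap estimate that is uniform in $d$ and $N$.

For Theorem B, the starting point is Seo's use of the area formula at $p=\frac43$, where the Euler–Lagrange system produces a rational map. We replace that map by a multivalued function, use only an inequality for its Jacobian, and count winding numbers.

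## 2. Minimizers

Put $s=p'$, so that $\frac1q+\frac1s=1-\frac1d$. The operator $T=D^{-1}$ is convolution with a kernel of size $|y|^{1-d}$. It is bounded from $L^p$ to $L^q$, and $\nabla T$ is bounded on $L^p$. Every admissible $\psi$ equals $TD\psi$, because the difference is harmonic and lies in $L^q$. Thus $S_{d,p}=\|T\|^{-1}$.

**Lemma 1.** *The infimum $S_{d,p}$ is attained. Every minimizer has a positive multiple $\psi$ such that, with $\phi=|D\psi|^{p-2}D\psi$,*
$$
D\psi=|\phi|^{s-2}\phi,\qquad D\phi=|\psi|^{q-2}\psi,\qquad \int|\psi|^q=\int|\phi|^s=S_{d,p}^d. \tag{1}
$$

*Proof.* We follow [10, 11]. Choose $\chi_n$ with $\|\chi_n\|_{q'}=1$ such that $h_n=T^*\chi_n$ satisfies $\|h_n\|_s\to\|T\|$. Ledoux's inequality [9] states that
$$
\|h\|_s\le C\|\nabla h\|_{q'}^{q'/s}\Big(\sup_{t>0}t^{d/2s}\|e^{t\Delta}h\|_\infty\Big)^{1-q'/s}.
$$
Together with Rellich's theorem, it shows that $h_n\to h\neq0$ a.e., after translations, dilations and passage to a subsequence.

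Let $g_n=|h_n|^{s-2}h_n/\|h_n\|_s^{s-1}$. Then $\|g_n\|_p=1$ and $\|Tg_n\|_q\ge\int\langle Tg_n,\chi_n\rangle=\|h_n\|_s$. Moreover $g_n\to g\ne0$ a.e. and weakly, and $Tg_n\to Tg$ a.e. along a subsequence. The Brezis–Lieb lemma gives
$$
\|T\|^q\le\|Tg\|_q^q+\|T\|^q(1-\|g\|_p^p)^{q/p}.
$$
Since $q>p$, this forces $\|g\|_p=1$ and $\|Tg\|_q=\|T\|$. Finally, (1) is the Euler–Lagrange equation under the normalization $\|D\psi\|_p^p=\|\psi\|_q^q$. ∎

**Lemma 2.** *Let $q\ge s>2$, and let $(\psi,\phi)\in L^q\times L^s$ solve the two equations in (1). Then $\psi,\phi\in C^2$, and $\psi\in L^r$ for all $q/2<r<\infty$.*

*Proof.* Let $G=\{|y|+|\psi|+|\phi|>R\}$ and
$$
\mathcal A(\zeta,\eta)=\big(T(1_G|\phi|^{s-2}\eta),\ T^*(1_G|\psi|^{q-2}\zeta)\big).
$$
Then $(\psi,\phi)=\mathcal A(\psi,\phi)+F$, where $F$ is bounded and $O(|y|^{1-d})$.

For $|\varepsilon|<1/q$ let $X_\varepsilon=L^{r_1}\times L^{r_2}$, with $1/r_1=1/q+\varepsilon$ and $1/r_2=1/s+\varepsilon$. We have $F\in X_\varepsilon$. By the Hölder and Hardy–Littlewood–Sobolev inequalities, $\mathcal A$ is a contraction on both $X_0$ and $X_\varepsilon$ when $R$ is large. The Neumann series gives $(\psi,\phi)\in X_\varepsilon$.

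It follows that $\phi$, and then $\psi$, lie in $W^{1,r}_{\rm loc}$ for all finite $r$. The nonlinearities are locally $C^{1,\alpha}$, so Schauder estimates finish the proof. ∎

Both lemmas hold, with the same proofs, for $2\bar\partial$ on $\mathbb C$. The second equation in (1) then contains the adjoint $-2\partial$.

We also use a Marcinkiewicz–Zygmund type observation. Suppose that $p<2<q$ and $\psi=\sum_i\psi_i$, where pointwise $|\psi|^2=\sum|\psi_i|^2$ and $|D\psi|^2=\sum|D\psi_i|^2$. Minkowski's inequality in $L^{q/2}$ and its reverse in $L^{p/2}$ give
$$
\|\psi\|_q^2\le\sum_i\|\psi_i\|_q^2,\qquad \|D\psi\|_p^2\ge\sum_i\|D\psi_i\|_p^2. \tag{2}
$$
Equality in the first inequality requires the functions $|\psi_i|$ to be proportional.

## 3. A scalar subsolution

In Sections 3–5 we take $d\ge3$ and
$$
p=\frac{2d}{d+1},\qquad q=s=\frac{2d}{d-1},\qquad \nu=q-2=\frac2{d-1},\qquad 2^*=\frac{2d}{d-2}.
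$$
We work on $\mathbb S^d$ with its uniform *probability* measure. Constants $C$ are independent of $d$ and $N$.

### The sphere

Let $D_S$ be the Dirac operator on $\mathbb S^d$, and put $\mathsf D=\frac2dD_S$. The following facts are standard [6].

* We have $D_S^2=\nabla^*\nabla+\frac{d(d-1)}4$.
* In stereographic coordinates, spinors are $\mathbb C^N$-valued functions with the same pointwise norm, and $D_S=\Omega^{-(d+1)/2}D\,\Omega^{(d-1)/2}$, where $\Omega=2/(1+|y|^2)$.
* We have $|\mathsf D|=1+\frac2dL$, where $L$ has spectrum $\{0,1,2,\dots\}$.
* The kernel of $L$ consists of the twistor spinors
$$
\psi_0=\frac{a+y\cdot b}{\sqrt{1+|y|^2}},\qquad a,b\in\mathbb C^N. \tag{3}
$$
In an orthonormal frame $(e_j)$ they satisfy $\nabla_j\psi_0=-\frac12e_j\cdot\mathsf D\psi_0$.

By (3), $|\psi_0|^2$ is the restriction of an affine function on $\mathbb R^{d+1}$, and $\|\psi_0\|_\infty\le\sqrt2\|\psi_0\|_2$. For any spinor $\chi$, the spinors $e_j\cdot\chi$ are orthogonal and have length $|\chi|$. Hence
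$$
\sum_j\langle\zeta,e_j\cdot\chi\rangle^2\le|\zeta|^2|\chi|^2. \tag{4}
$$

By conformal covariance and Lemmas 1 and 2, each minimizer yields, after multiplication by a constant, a $C^2$ solution on $\mathbb S^d$ of
$$
\mathsf D\psi=v^\nu\phi,\qquad \mathsf D\phi=u^\nu\psi,\qquad u=|\psi|,\quad v=|\phi|. \tag{5}
$$
Its energy $E=\int u^q=\int v^q$ satisfies $S_{d,p}=\frac d2|\mathbb S^d|^{1/d}E^{1/d}$. Testing with (3) for $a=b$ shows that $E\le1$.

Put
$$
\mathcal Q(f)=\int f^2+\frac4{d(d-2)}\int|\nabla f|^2.
$$
The sharp Sobolev inequality is $\mathcal Q(f)\ge\|f\|_{2^*}^2$. Dolbeault, Esteban, Figalli, Frank and Loss [4] proved that there is an absolute constant $c_0>0$ with
$$
\mathcal Q(f)-\|f\|_{2^*}^2\ge\frac{c_0}d\inf_{c,J}\mathcal Q\big(f-cJ^{1/2^*}\big),\qquad f\in H^1(\mathbb S^d). \tag{6}
$$
Here $c\in\mathbb R$, and $J$ ranges over the Jacobians of conformal maps of $\mathbb S^d$.

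### The differential inequality

Define
$$
\rho=\frac{u^q+v^q}2,\qquad f=\rho^{1/2^*},\qquad \theta=\frac{d^3}{(d-1)^2(d+2)}.
$$
Note that $1<\theta\le1+Cd^{-2}$.

**Lemma 3.** *On $\{f>0\}$,*
$$
f-\frac4{d(d-2)}\Delta f\le\theta\,(uv)^\nu f. \tag{7}
$$

*Proof.* The function $f$ is $C^2$ on $\{f>0\}$. By (5), if one of $u,v$ vanishes on an open set, so does the other. Thus $\{uv>0\}$ is dense in $\{f>0\}$, and it suffices to work there. Set
$$
n_j=\frac{\langle\psi,e_j\cdot\phi\rangle}{uv},\qquad \alpha=\frac d2\,\frac{v^q}{uv},\qquad \beta=\frac d2\,\frac{u^q}{uv},\qquad \kappa=\frac{d-2}{d-1},
$$
$$
Y=\nabla\log u+\alpha n,\qquad Z=\nabla\log v-\beta n.
$$
By (4), $|n|\le1$.

Let $P_j=\nabla_j+\frac1de_j\cdot D_S$, so that $|\nabla\psi|^2=|P\psi|^2+\frac1d|D_S\psi|^2$. We have $|D_S\psi|=\alpha u$ and $u^2Y_j=\langle\psi,\nabla_j\psi+e_j\cdot D_S\psi\rangle$. The formula for $D_S^2$ therefore gives
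$$
\operatorname{div}(u^2Y)=|P\psi|^2-\frac{d-1}d\alpha^2u^2+\frac{d(d-1)}4u^2.
$$
Since $\sum_je_j\cdot P_j\psi=0$, we have $|P_1\psi|^2\le\frac{d-1}d|P\psi|^2$ in every orthonormal frame. Choose $e_1$ parallel to the vector
$$
(\langle\psi,P_j\psi\rangle)_j=u^2\big(Y-\tfrac{d-1}d\alpha n\big).
$$
This gives $|P\psi|^2\ge\frac d{d-1}u^2|Y-\frac{d-1}d\alpha n|^2$. Using $\nabla\log u=Y-\alpha n$, we obtain
$$
\operatorname{div}Y+\kappa|Y|^2\ge\frac{d(d-1)}4-\frac{d-1}d\alpha^2(1-|n|^2).
$$
The same inequality holds for $Z$, with $\beta$ in place of $\alpha$.

Let $t=\alpha/(\alpha+\beta)$ and $W=(1-t)Y+tZ$. The terms containing $n$ cancel, so $W=\frac1q\nabla\log\rho$ and $\nabla\log f=\kappa W$. Put
$$
A=\sqrt{t(1-t)}\,\nabla\log(v/u),\qquad B=\sqrt{\alpha\beta}\,n.
$$
Then
$$
\sqrt{t(1-t)}\,(Z-Y)=A-B,\qquad \nabla t=q\sqrt{t(1-t)}\,A,\qquad (1-t)\alpha^2+t\beta^2=\alpha\beta.
$$
Consequently
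$$
\frac{\Delta f}{\kappa f}=\operatorname{div}W+\kappa|W|^2\ge\frac{d(d-1)}4-\frac{d-1}d(\alpha\beta-|B|^2)+qA\cdot(A-B)-\kappa|A-B|^2.
$$
The last two terms add up to
$$
\frac{d+2}{d-1}\Big|A-\frac{2B}{d+2}\Big|^2-\frac{d-1}d\,\theta|B|^2.
$$
Since $\theta\ge1$ and $|B|^2\le\alpha\beta=\frac{d^2}4(uv)^\nu$, inequality (7) follows. ∎

**Proposition 4.** *For every $d\ge3$ we have $\theta^{-d/2}\le E\le1$, that is,*
$$
\theta^{-1/2}\,\frac d2|\mathbb S^d|^{1/d}\le S_{d,p}\le\frac d2|\mathbb S^d|^{1/d}.
$$
*Moreover,*
$$
\mathcal Q(f)-\|f\|_{2^*}^2\le Cd^{-2},\qquad \|u^q-v^q\|_1\le Cd^{-1/2}. \tag{8}
$$

*Proof.* Test (7) with $(f-\varepsilon)_+$ and let $\varepsilon\downarrow0$. This gives $f\in H^1$ and $\mathcal Q(f)\le\theta\int(uv)^\nu f^2$. With $\tau=(u^q-v^q)/(2\rho)$, we have
$$
(uv)^\nu f^2=\rho(1-\tau^2)^{1/d}\le\rho(1-\tau^2/d).
$$
Hence
$$
E\le E^{1-2/d}=\|f\|_{2^*}^2\le\mathcal Q(f)\le\theta E-\frac1d\int\rho\tau^2.
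$$
All the assertions follow, the last one by Cauchy–Schwarz. ∎

## 4. Minimizers are close to twistor spinors

Fix any sequence of dimensions $d\to\infty$, and a minimizer in each, normalized as in (5). Limits refer to this sequence. Call a sequence of functions or spinors *negligible* if its $L^k$ norms tend to zero for every fixed $k<\infty$. A sequence that tends to zero in measure and is bounded in every $L^k$ is negligible.

**Lemma 5.** *If $\|\rho-1\|_1\to0$, then $u-1$ and $v-1$ are negligible.*

*Proof.* Since $|f-1|^{2^*}\le|\rho-1|$, we have $\|f-1\|_{2^*}\to0$. In particular, the measure $m$ of $\{f>2\}$ tends to zero.

Put $\mu=4/(d-2)$, which we may assume is at most $1$, and note that $(uv)^\nu\le f^\mu$. Fix $k_0>2$. For $2\le k\le k_0$ set
$$
g=(f-2)_+,\qquad c_k=\frac{4(k-1)}{k^2},\qquad I(k)=\int g^{k+k\mu/2}.
$$
Test (7) with $g^{k-1}$ and apply the sharp Sobolev inequality to $g^{k/2}$. The result is
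$$
c_k\big(I^{1-2/d}-I\big)\le\int_{\{f>2\}}G,\qquad G=(\theta f^\mu-1)fg^{k-1}-c_kg^k(g^{k\mu/2}-1).
$$

Where $0<g\le1$, we have $G\le C/d$. Where $g\ge1$, we have $f=g+2\le3g$, so $\theta f^\mu\le(1+C/d)g^\mu$. There we also have
$$
c_k(g^{k\mu/2}-1)\ge\frac{kc_k}2(g^\mu-1)\ge g^\mu-1.
$$
Using $g^\mu-1\le\mu g$, we conclude that on this set
$$
G\le2(g^\mu-1)g^{k-1}+\frac Cdg^{k+\mu}\le\frac Cdg^{k+k\mu/2}.
$$
Since $I^{1-2/d}-I\ge\frac2dI\log\frac1I$, it follows that
$$
I(k)\log\frac1{I(k)}\le C_1\big(I(k)+m\big),
$$
where $C_1$ depends only on $k_0$.

For large $d$ this excludes the value $I(k)=e^{-2C_1}$. The function $I$ is continuous in $k$, and $I(2)\to0$. Hence $I(k_0)<1$, and so $\|f\|_{k_0}\le3$, for large $d$.

Thus $f$, $u$ and $v$ are bounded in every $L^k$. By the hypothesis and (8), $u$ and $v$ tend to $1$ in measure. ∎

**Lemma 6.** *After conformal transformations, $u-1$ and $v-1$ are negligible and*
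$$
\int_{\mathbb S^d}x\,u^q=0. \tag{9}
$$

*Proof.* Conformal maps preserve (5), and $u^q$, $v^q$ and $\rho$ transform as densities. By (6), (8) and $E\to1$, we can arrange that $\|f-1\|_{2^*}\to0$. Then $\|\rho-1\|_1\to0$, and Lemma 5 applies.

By Hersch's lemma [7], there is a conformal dilation $\Phi$ of the sphere with $\int\Phi(x)u^q=0$. For some unit vector $e$ and some $\delta\in[0,1)$, this map and its Jacobian satisfy
$$
e\cdot\Phi(x)=\frac{\tau+\delta}{1+\delta\tau},\qquad J(x)=\Big(\frac{\sqrt{1-\delta^2}}{1+\delta\tau}\Big)^d,\qquad \tau=e\cdot x.
$$
Averaging over $\pm\tau$ gives $\int e\cdot\Phi\ge\delta\int(1-\tau^2)\ge\delta/2$. Also $|e\cdot\Phi|\le\delta+2|\tau|$ and $\|\tau\|_2\le d^{-1/2}$. Hence
$$
\delta/2\le\|u^q-1\|_2\,(\delta+2d^{-1/2}),
$$
so $\delta=o(d^{-1/2})$.

It follows that $J\to1$ in measure. Since $\int J=1$, also $J\to1$ in $L^1$. Push the solution forward by $\Phi$. Then (9) holds, and the new density $\tilde\rho$ satisfies $\|\tilde\rho-1\|_1=\|\rho-J\|_1\to0$. Apply Lemma 5 again. ∎

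We keep this normalization. Let $\psi_0$ be the orthogonal projection of $\psi$ onto $\ker L$, and put $\phi_0=\mathsf D\psi_0$.

**Lemma 7.** *The spinors $\psi-\psi_0$ and $\phi-\phi_0$ are negligible. For large $d$ we have $|\psi_0|,|\phi_0|\le2$.*

*Proof.* We have $|v^\nu-1|v\le\nu|v-1|(1+v)$, and likewise for $u$. So (5) and Lemma 6 give
$$
\|\mathsf D\psi-\phi\|_2+\|\mathsf D\phi-\psi\|_2=o(1/d).
$$
Let $\psi'$ and $\phi'$ be the components of $\psi$ and $\phi$ orthogonal to $\ker L$. Then
$$
(1+\tfrac2d)(\|\psi'\|_2+\|\phi'\|_2)\le\|\psi'\|_2+\|\phi'\|_2+o(1/d).
$$
Hence $\psi-\psi_0$ and $\phi-\phi_0$ tend to zero in $L^2$. The uniform bounds follow from (3). The differences are therefore bounded in every $L^k$, and so are negligible. ∎

## 5. Exact symmetry and the proof of Theorem A

Rotate the sphere so that the affine function $|\psi_0|^2$ depends only on $x_{d+1}$. In (3), this means that
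$$
\langle a,y\cdot b\rangle=0\quad\text{for all }y\in\mathbb R^d. \tag{10}
$$
Write $r=|y|$ and $\hat y=y/r$. Define closed real subspaces of the space of $L^2$ spinors on $\mathbb S^d$ by
$$
\mathcal R_1=\{f_1(r)\,a+f_2(r)\,\hat y\cdot b\},\qquad \mathcal R_2=\{g_1(r)\,\hat y\cdot a+g_2(r)\,b\},
$$
where the coefficient functions are real.

**Proposition 8.** *For all sufficiently large $d$ in the sequence, $\psi\in\mathcal R_1$.*

*Proof.* Write $(\zeta,\eta)=\int\langle\zeta,\eta\rangle$, and let $\Pi_i$ be the orthogonal projection onto $\mathcal R_i$.

**Step 1: properties of the projections.** For $g\in C_c^\infty(0,\infty)$ and a constant spinor $c$,
$$
T(g\,\hat y\cdot c)=-\Big(\int_r^\infty g\Big)c,\qquad T(gc)=-r^{1-d}\Big(\int_0^rg(t)t^{d-1}dt\Big)\hat y\cdot c. \tag{11}
$$
Thus the bounded self-adjoint operator $\mathsf D^{-1}$ maps $\mathcal R_1$ into $\mathcal R_2$, and $\mathcal R_2$ into $\mathcal R_1$. Therefore $\mathsf D\Pi_1=\Pi_2\mathsf D$ and $\mathsf D\Pi_2=\Pi_1\mathsf D$. In particular, both projections commute with $L$.

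By (10), the elements of $\mathcal R_i$ have constant length on each sphere $\{r=\text{const}\}$. The projection $\Pi_i$ acts on each of these spheres separately. So $|\Pi_i\zeta|^2$ is at most the spherical mean of $|\zeta|^2$, and $\Pi_i$ is a contraction on $L^k$ for $2\le k\le\infty$.

Put
$$
\psi_*=\Pi_1\psi,\qquad \phi_*=\Pi_2\phi,\qquad \zeta=\psi-\psi_*,\qquad \chi=\phi-\phi_*.
$$
Since $\psi_0\in\mathcal R_1$ and $\phi_0\in\mathcal R_2$, the spinors $\psi_*-\psi_0$ and $\phi_*-\phi_0$ are negligible. The projection of $\zeta$ onto $\ker L$ is $(1-\Pi_1)\psi_0=0$. Hence
$$
\mathcal E:=(\zeta,L\zeta)\ge\|\zeta\|_2^2.
$$
We must show that $\mathcal E=0$.

**Step 2: the equation for the remainder.** The map $F(w)=|w|^\nu w$ preserves the bounded elements of each $\mathcal R_i$. Its derivative is $F'(w)=|w|^\nu(1+\nu\pi_w)$, where $\pi_w$ is the orthogonal projection onto $\mathbb Rw$. Define the nonnegative symmetric matrix fields
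$$
M_1=\int_0^1F'(\psi_*+t\zeta)\,dt,\qquad M_2=\int_0^1F'(\phi_*+t\chi)\,dt.
$$
Projecting (5) gives
$$
\mathsf D\zeta=(1-\Pi_2)M_2\chi,\qquad \mathsf D\chi=(1-\Pi_1)M_1\zeta.
$$
In particular, $(\chi,M_2\chi)=(\chi,\mathsf D\zeta)=(\zeta,M_1\zeta)$.

Let $\eta=\mathsf D|\mathsf D|^{-1}\zeta$. Then $\eta\perp\mathcal R_2$, $\|\eta\|_2=\|\zeta\|_2$ and $(\eta,L\eta)=\mathcal E$. By Cauchy–Schwarz,
$$
2(\zeta,|\mathsf D|\zeta)=2(\eta,M_2\chi)\le(\eta,M_2\eta)+(\zeta,M_1\zeta).
$$
Equivalently,
$$
\frac4d\mathcal E\le(\eta,(M_2-1)\eta)+(\zeta,(M_1-1)\zeta). \tag{12}
$$

Set
$$
\xi=\frac{\psi_0}{\max(1,|\psi_0|)}\in\mathcal R_1,\qquad h=\max(1,u,v,|\psi_*|,|\phi_*|).
$$
Let $\omega$ be the pointwise operator norm of $\int_0^1\pi_{\psi_*+t\zeta}\,dt-\xi\otimes\xi$. By Lemmas 6 and 7 and Step 1, $h-1$ is negligible, $0\le\omega\le1$, and $\omega\to0$ in measure. With $V=2(h^\nu-1)/\nu+\omega$, we have
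$$
M_1-1\le\nu(\xi\otimes\xi+V),\qquad M_2-1\le\nu(1+V). \tag{13}
$$

**Step 3: $V$ is small as a quadratic form.** Fix $K\ge1$. Since $1+K\nu V\le h^{2K\nu}e^{K\nu\omega}$ and $\nu d\le3$,
$$
\int(1+K\nu V)^d\le\int h^{6K}e^{3K\omega}\longrightarrow1.
$$
For large $d$ and any $H^1$ spinor $w$, the Hölder, Sobolev and Kato inequalities and the formula for $D_S^2$ give
$$
\int(1+K\nu V)^2|w|^2\le2^{2/d}\mathcal Q(|w|)\le2^{2/d}\frac d{d-2}\|\mathsf Dw\|_2^2.
$$
The square root is operator monotone, so
$$
1+K\nu V\le\Big(1+\frac Cd\Big)\Big(1+\frac2dL\Big).
$$
Thus $V\le CK^{-1}(1+L)$ for large $d$, with $C$ independent of $K$. Since $K$ is arbitrary, $V\le o(1)(1+L)$.

Insert this and (13) into (12), and use $\|\eta\|_2^2\le\mathcal E$ and $\nu d\to2$. We obtain
$$
(1-o(1))\,\mathcal E\le\|g\|_2^2,\qquad\text{where } g:=\langle\zeta,\xi\rangle. \tag{14}
$$

**Step 4: an upper bound for $g$.** We expand $g$ in spherical harmonics. Both $\xi$ and $x_{d+1}\xi$ lie in $\mathcal R_1$, so $g$ is orthogonal to $1$ and to $x_{d+1}$.

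Let $X$ be a linear function of $x_1,\dots,x_d$ with $\|X\|_2=1$. Then $\|X\|_4^4\le3$. By (9), and because $|\psi_*|$ depends only on $x_{d+1}$,
$$
0=\int X(|\psi|^q-|\psi_*|^q)=q\int X\langle\zeta,\tilde\xi\rangle,\qquad \tilde\xi=\int_0^1F(\psi_*+t\zeta)\,dt.
$$
The difference $\tilde\xi-\xi$ is negligible. Hence, uniformly in $X$,
$$
\Big|\int Xg\Big|\le\|X\|_4\|\tilde\xi-\xi\|_4\|\zeta\|_2\le o(1)\sqrt{\mathcal E}.
$$
So the part of $g$ of degree at most one has norm at most $o(1)\sqrt{\mathcal E}$.

For the remaining part, split $\zeta=\zeta^<+\zeta^>$ according to $L\le\sqrt d$ and $L>\sqrt d$. Then $\|\zeta^>\|_2^2\le d^{-1/2}\mathcal E$, and
$$
\|\nabla\zeta^<\|_2^2=\big(\zeta^<,(dL+L^2+\tfrac d4)\zeta^<\big)\le\big(\tfrac54d+\sqrt d\big)\mathcal E.
$$
The twistor equation and (4) give $|\nabla|\psi_0||\le\frac12|\phi_0|$ and
$$
\sum_j\langle\zeta^<,\nabla_j\xi\rangle^2\le|\phi_0|^2|\zeta^<|^2\le4|\zeta^<|^2.
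$$
Since $|\xi|\le1$, it follows that
$$
\|\nabla\langle\zeta^<,\xi\rangle\|_2^2\le\big(\tfrac54+o(1)\big)d\,\mathcal E.
$$
On harmonics of degree at least two, $-\Delta\ge2(d+1)$. Combining these estimates, we get
$$
\|g\|_2^2\le\big(\tfrac58+o(1)\big)\mathcal E.
$$
Together with (14), this forces $\mathcal E=0$ for large $d$. ∎

*Proof of Theorem A.* The sequence of dimensions, matrix sizes and minimizers was arbitrary. So there is an absolute $d_0$ such that, for $d\ge d_0$, every minimizer on $\mathbb R^d$ is conformally equivalent to one of the form
$$
\psi=\psi_1+\psi_2,\qquad \psi_1=f_1(r)\,a,\qquad \psi_2=f_2(r)\,\hat y\cdot b,
$$
where $a$ and $b$ satisfy (10). By Step 1, $D\psi=g_1(r)\,\hat y\cdot a+g_2(r)\,b$. These two summands are pointwise orthogonal, so each lies in $L^p$. By (11), they are $D\psi_1$ and $D\psi_2$.

The scalar Sobolev inequality gives $\|D\psi_1\|_p\ge K_{d,p}\|\psi_1\|_q$. The same holds for $\psi_2$, because its Kelvin transform is $-r^{1-d}f_2(1/r)\,b$. By (2), $S_{d,p}\ge K_{d,p}$, and hence $S_{d,p}=K_{d,p}$.

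Equality holds at every step. So each nonzero component comes from a radial scalar optimizer:
$$
f_1=c_1(1+\lambda_1r^q)^{-(d-1)/2},\qquad f_2=c_2\,r\,(1+\lambda_2r^q)^{-(d-1)/2}.
$$
These functions are not proportional, so equality in (2) forces one component to vanish. This gives the stated optimizers. The formula for $K_{d,p}$ is the Aubin–Talenti value. ∎

## 6. Proof of Theorem B

In the plane, $D$ is a direct sum of copies of $2\bar\partial$ and $2\partial$, up to constant unitary matrices. By (2) and complex conjugation, $S_{2,p}$ is therefore the sharp constant for $2\bar\partial$. This constant is $2/\|\mathcal C\|$.

After changing the sign of $\phi$, Lemma 1 associates to each minimizer a solution of
$$
2\bar\partial\psi=-v^{s-2}\phi,\qquad 2\partial\phi=u^{q-2}\psi,\qquad u=|\psi|,\quad v=|\phi|. \tag{15}
$$
Here $\frac1q+\frac1s=\frac12$, and $E:=\int u^q=\int v^s=S_{2,p}^2$.

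The system is invariant under $(\psi,\phi,q,s)\mapsto(\bar\phi,-\bar\psi,s,q)$. We may therefore assume that $k:=q/s\ge1$, that is, $p\ge\frac43$. Note that
$$
1+k=\frac q2,\qquad q-1=k+\frac q2,\qquad s-1=\frac1k+\frac s2. \tag{16}
$$

### Zeros and behaviour at infinity

**Lemma 9.** *As $z\to\infty$, we have $v=O(|z|^{-2/s})$ and $u=O(|z|^{-2/q-\varepsilon})$ for some $\varepsilon>0$.*

*Proof.* Let $M=(u^q+v^s)^{1/2}\in L^2$. The scaling
$$
(\psi,\phi)\mapsto\big(R^{2/q}\psi(z_1+R\,\cdot),\ R^{2/s}\phi(z_1+R\,\cdot)\big)
$$
preserves (15) and $\int M^2$.

Suppose that $M(z)>4/|z|$. Let $z_1$ maximize $M\operatorname{dist}(\cdot,\partial B)$ on the disc $B=B(z,|z|/2)$, and rescale with $R=1/M(z_1)$. The rescaled solution has $M(0)=1$ and $M\le2$ on the unit disc. Interior Hölder estimates give $\int_BM^2\ge c>0$. This is impossible for large $|z|$, so $M=O(1/|z|)$.

The functions $R^{2/q}\psi(R\,\cdot)$ are therefore uniformly Hölder continuous on $\{1\le|z|\le2\}$. By Lemma 2, their $L^r$ norms are $O(R^{2/q-2/r})$ for some $r<q$. By interpolation, their suprema on this annulus are $O(R^{-\varepsilon})$. ∎

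Let $\mathcal Z\subset\widehat{\mathbb C}$ consist of $\infty$ and the common zeros of $\psi$ and $\phi$. At $z_0\in\mathcal Z$ we use the coordinate $w=z-z_0$, or $w=1/z$ if $z_0=\infty$. Say that a function *has order $j$* at $z_0$ if $j$ is a positive integer and the function divided by $w^j$ has a finite nonzero limit. Put
$$
\sigma=\log v-k\log u.
$$

**Lemma 10.** *The set $\mathcal Z$ is finite, and $\sigma$ extends to a continuous map $\widehat{\mathbb C}\to[-\infty,\infty]$. At each $z_0\in\mathcal Z$:*

* *if $\sigma(z_0)<\infty$, then $\psi$ has an order $m(z_0)\ge1$;*
* *if $\sigma(z_0)>-\infty$, then $\bar\phi$ has an order $n(z_0)\ge1$.*

*Proof.* Fix $z_0\in\mathcal Z$. Let $m$ be the supremum of the exponents $\alpha$ with $u=O(|w|^\alpha)$, and define $n$ in the same way for $v$. By Lemmas 2 and 9, $m>2/q$ and $n\ge2/s$.

Expanding the Cauchy kernel gives the following standard fact. Suppose that $F\to0$ at $z_0$ and $\partial F/\partial\bar z=O(|w|^\alpha)$, where $\alpha>1$ is not an integer. Then $F$ equals a polynomial in $w$ plus $O(|w|^{\alpha-1})$. Applying this to (15) and using (16), we find:

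* either $\psi$ has order $m$, or $m\ge(s-1)n-1=\frac nk+\big(\frac{sn}2-1\big)$;
* either $\bar\phi$ has order $n$, or $n\ge(q-1)m-1=km+\big(\frac{qm}2-1\big)$.

There are four cases.

1. If both functions have an order, then $\sigma=(n-km)\log|w|+\text{const}+o(1)$.
2. If only $\psi$ has an order, then $n>km$, so $\sigma\to-\infty$.
3. If only $\bar\phi$ has an order, then $n\ge1>2/s$. Hence $km>n$ and $\sigma\to+\infty$.
4. If neither has an order, the two inequalities force $m=n=\infty$.

In the first three cases, $z_0$ is isolated in $\mathcal Z$. It remains to exclude the fourth.

In that case $F=(\psi,\bar\phi)$ satisfies $|\partial F/\partial\bar w|\le C|F|$ near $w=0$. Apply the Cauchy–Pompeiu formula and the maximum principle to $F/w^j$. For every $j$ this gives
$$
\sup_{|w|\le r}|F/w^j|\le r^{-j}\sup_{|w|=r}|F|+4Cr\sup_{|w|\le r}|F/w^j|.
$$
Take $r$ small and let $j\to\infty$. We find that $F=0$ near $z_0$.

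The points of the fourth kind thus form an open set. This set is also closed, since all other points of the closed set $\mathcal Z$ are isolated. As the solution is nontrivial, it is empty. ∎

### The lower bound

On $\{uv>0\}$ consider the multivalued function
$$
\Lambda=\log\phi-k\log\bar\psi=\sigma+i\vartheta,\qquad \vartheta=\arg\phi+k\arg\psi.
$$
Its differential is single-valued, and (15) gives
$$
\partial\Lambda=\frac{u^q+kv^s}{2\phi\bar\psi}. \tag{17}
$$
We have $v^s=u^qe^{s\sigma}$ and, by (16), $u^2v^2=u^qe^{2\sigma}$. Therefore
$$
u^q=h_0(\sigma)|\partial\Lambda|^2,\qquad h_0(\sigma)=\frac{4e^{2\sigma}}{(1+ke^{s\sigma})^2}.
$$

Let $0\le h\le h_0$ be smooth, with compact support in $\mathbb R\setminus\sigma(\mathcal Z)$. Put $H_-(t)=\int_{-\infty}^th$ and $H_+(t)=\int_t^\infty h$. Then
$$
h(\sigma)\big(|\partial\Lambda|^2-|\bar\partial\Lambda|^2\big)\,dA=h(\sigma)\,d\sigma\wedge d\vartheta
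=d\big(H_-(\sigma)\,d\arg\phi-kH_+(\sigma)\,d\arg\psi\big).
$$
The one-form in parentheses is $C^1$ on $\widehat{\mathbb C}\setminus\mathcal Z$. Indeed, on that set $H_-(\sigma)$ vanishes near the zeros of $\phi$, and $H_+(\sigma)$ vanishes near the zeros of $\psi$. Both coefficients are constant near each point of $\mathcal Z$.

Stokes' theorem and Lemma 10 now give
$$
E\ge\int h(\sigma)|\bar\partial\Lambda|^2\,dA+2\pi\sum_{z_0\in\mathcal Z}\Big(n(z_0)H_-(\sigma(z_0))+k\,m(z_0)H_+(\sigma(z_0))\Big), \tag{18}
$$
where terms with $H_\pm=0$ are omitted. All terms are nonnegative, and the point $\infty$ alone contributes at least $2\pi\int h$. Letting $h\uparrow h_0$ a.e., we obtain
$$
E\ge2\pi\int_{\mathbb R}h_0=\int_{\mathbb C}\frac{4\,dA}{(1+k|z|^s)^2}=\frac{16\pi^2k^{-2/s}}{qs\sin(2\pi/q)}. \tag{19}
$$

Direct differentiation shows that
$$
\psi=\Big(\frac2{1+k|z|^s}\Big)^{2/q},\qquad \phi=z\psi^k
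$$
solves (15). For this pair, $\int u^q=\int v^s$ equals the right side of (19). Hence (19) is an equality. Since $\sin(2\pi/q)=\sin(2\pi/s)$, this proves the formula in Theorem B for all $p$.

### The extremals

Let $k>1$. Equality in the limit of (18) forces
$$
\mathcal Z=\{\infty\},\qquad \sigma(\infty)=+\infty,\qquad n(\infty)=1,\qquad \bar\partial\Lambda=0\ \text{ on }\{uv>0\}.
$$
The function $G=2\phi\bar\psi/(u^q+kv^s)$ is continuous on $\mathbb C$. Where it is nonzero it equals $1/\partial\Lambda$, by (17), and so is holomorphic. By Radó's theorem, $G$ is entire. Since $|G|\le2uv^{1-s}/k$ and $v\sim c/|z|$ at infinity, $G$ is a polynomial.

We have $2\partial\sigma=1/G$. If $G$ were constant, $\sigma$ would be affine. If $\deg G\ge2$, then $\sigma$ would be bounded near infinity. Both contradict $\sigma(\infty)=+\infty$. Hence $G=(z-z_0)/\mu$ and
$$
\Lambda=\mu\log(z-z_0)+\text{const}.
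$$
Here $\mu>0$, because $\sigma$ is single-valued and tends to $+\infty$ at infinity. So $\sigma<\infty$ on $\mathbb C$, and $\psi$ has no zeros. The increment of $\vartheta$ around a large circle is then $2\pi n(\infty)=2\pi$, which gives $\mu=1$.

Thus $\phi=c\,(z-z_0)\bar\psi^k$ for some constant $c\neq0$ and a continuous branch of the power. The identity $G=z-z_0$ becomes
$$
2c\,\bar\psi^{\,k+1}=u^q\big(1+k|c(z-z_0)|^s\big).
$$
Hence $\arg\psi$ is constant, and $u^{q/2}=2|c|/(1+k|c(z-z_0)|^s)$. This is the family stated for $p>\frac43$, and all its members are extremal by invariance.

For $p<\frac43$, the symmetry of (15) shows that the extremals are the multiples of the corresponding functions $\bar\phi$. The scalar Aubin–Talenti function is not among them, so $S_{2,p}<K_{2,p}$ in that range. ∎
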